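# The Lieb–Solovej conjecture for compact Lie groups, and hypercontractivity on flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every irreducible representation of every compact connected Lie group, coherent states maximize the integral of every convex function of the Husimi function. They are the only maximizers unless the convex function is affine. We prove this for the larger class of log-plurisubharmonic functions on a flag manifold, with any real dominant weight. Consequences on all flag manifolds include a sharp strong hypercontractivity theorem, a Faber–Krahn inequality and a sharp Remez inequality.

## 1. Introduction

### 1.1. Previous results

Let $\gamma$ be the standard Gaussian measure. Janson's strong hypercontractivity theorem [Ja] states that
$$\|f(\sqrt{p/q}\;\cdot)\|_{L^q(\gamma)}\le \|f\|_{L^p(\gamma)},\qquad 0<p<q, \tag{1}$$
for holomorphic $f$. Graczyk, Kemp, Loeb and Żak [GKLZ] showed that it suffices for $\log|f|$ to be subharmonic, and studied which other measures behave in this way.

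For holomorphic $f$, inequality (1) is the sharp $L^p$ inequality for Heisenberg coherent states, and its derivative in the exponent is Wehrl's entropy inequality (Lieb [Li], Carlen [Ca]). Lieb and Solovej conjectured that highest weight states have the corresponding extremal property for a large class of Lie groups [LS2].

For compact groups the problem is as follows. Let $K$ be a compact connected Lie group with Haar probability measure $dk$. Let $V$ be an irreducible unitary representation with unit highest weight vector $v$. The Husimi function of a density matrix $D$ on $V$ is $Q_D(k)=\langle kv,Dkv\rangle$. The *coherent states* are the projections onto the vectors $kv$. Do they maximize $\int_K\Phi(Q_D)\,dk$ for every convex $\Phi$?

The best previous results are these.

* **All convex functions, special representations.** Lieb and Solovej proved the conjecture for $SU(2)$ [LS1] and for the symmetric representations of $SU(N)$ [LS2]. The equality cases are due to Frank [Fr], Kulikov–Nicola–Ortega-Cerdà–Tilli [KNOT] and Nicola–Riccardi–Tilli [NRT].
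* **All representations, special functions.** Sugita [Su] treated integer powers. Zhang [Zh] recently treated $x\log x$ and all positive real powers, with the equality cases.

For noncompact groups of rank one see Kulikov [Ku] and [GR]. Noncompact groups are not treated here.

### 1.2. New results

**Theorem A.** *Let $K$ be any compact connected Lie group and $V$ any irreducible unitary representation. For every density matrix $D$ on $V$ and every continuous convex $\Phi:[0,1]\to\mathbb R$,*
$$\int_K\Phi(Q_D(k))\,dk\le\int_K\Phi\big(|\langle v,kv\rangle|^2\big)\,dk .$$
*If $\Phi$ is not affine, equality holds if and only if $D$ is a coherent state.*

The extreme convex functions are $(x-t)_+$. The known inequalities for powers say that the deficit for $(x-t)_+$, as a function of $t$, has a nonnegative Mellin transform on a real half-line. Theorem A says that the deficit itself is nonnegative.

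As in [GKLZ], holomorphy can be dropped. Let $G$ be a connected, simply connected, complex semisimple group, with Iwasawa decomposition $G=KAN$. Write $A=\exp\mathfrak a$, $T=\exp(i\mathfrak a)$ and $B=TAN$, and let $B^-=N^-TA$ be the opposite Borel subgroup. We identify $\mathfrak a$ with $\mathfrak a^*$ by the Killing form. Let $\rho$ be half the sum of the positive roots.

For a simple root $\beta$, let $\beta^\vee$ be the coroot, $\varpi_\beta$ the fundamental weight, and $v_\beta$ a unit highest weight vector of weight $\varpi_\beta$. For $\lambda\in\mathfrak a^*$ put $\lambda_\beta=\lambda(\beta^\vee)$ and
$$\sigma_\lambda(g)=\sum_\beta\lambda_\beta\log\|gv_\beta\|^2,\qquad\text{so that}\quad \sigma_\lambda(ke^Hn)=2\lambda(H).$$
We call $\lambda$ *dominant* if all $\lambda_\beta\ge0$. No integrality is required. In this case $\sigma_\lambda$ is plurisubharmonic (psh).

Fix a dominant $\lambda\ne0$. Let $\mathcal P_\lambda$ be the set of functions $U:G\to[0,\infty)$, not identically zero, such that
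$$\log U\text{ is psh},\qquad U(gb)=e^{\sigma_\lambda(b)}U(g)\quad(g\in G,\ b\in B).$$
Restricted to $K$, these are exactly the functions $e^\varphi$ with $\varphi$ an $\omega_\lambda$-psh function on $G/B=K/T$, where $\omega_\lambda=dd^c\sigma_\lambda$. The model function and its integral are
$$U_\lambda(g)=\prod_\beta|\langle v_\beta,gv_\beta\rangle|^{2\lambda_\beta},\qquad \int_KU_\lambda\,dk=\frac1{d_\lambda},\qquad d_\lambda=\prod_{\gamma>0}\frac{\langle\lambda+\rho,\gamma\rangle}{\langle\rho,\gamma\rangle}. \tag{2}$$
Here $\gamma$ runs over the positive roots. Call $U\in\mathcal P_\lambda$ *normalized* if $d_\lambda\int_KU\,dk=1$. Call it *coherent* if it is a multiple of $U_\lambda(k_0\,\cdot)$ for some $k_0\in K$.

**Theorem B.** *Let $U\in\mathcal P_\lambda$ be normalized. Then $U\le1$ on $K$, and for each $t\in(0,1)$,*
$$\int_K(U-t)_+\,dk\le\int_K(U_\lambda-t)_+\,dk, \tag{3}$$
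*with equality if and only if $U$ is coherent.*

*Consequently $\int_K\Phi(U)\le\int_K\Phi(U_\lambda)$ for every continuous convex $\Phi:[0,1]\to(-\infty,\infty]$ that is finite on $(0,1)$. If $\Phi$ is not affine and the right side is finite, equality holds only for coherent $U$.*

Put $m=\max_\beta\lambda_\beta$ and $\theta_\gamma=\langle\lambda,\gamma\rangle/\langle\rho,\gamma\rangle$. Each $\theta_\gamma$ is a weighted average of the $\lambda_\beta$, so $\max_\gamma\theta_\gamma=m$. We write $|\Omega|$ for Haar measure on $K$.

**Corollary C.** *Let $U\in\mathcal P_\lambda$.*

1. *(Strong hypercontractivity.) Put $\|U\|_{(p)}=(d_{p\lambda}\int_KU^p\,dk)^{1/p}$. If $q>0$, $-1/m<p<q$ and $p\neq0$, then $\|U\|_{(q)}\le\|U\|_{(p)}$. Equality holds if and only if $U$ is coherent.*
2. *(Faber–Krahn inequality.) Let $U$ be normalized and let $\Omega\subset K$ satisfy $0<|\Omega|<1$. Let $\Omega^*$ be the superlevel set of $U_\lambda$ with the same measure. Then $\int_\Omega U\le\int_{\Omega^*}U_\lambda$. Equality holds if and only if $U$ is coherent and $\Omega$ is, up to a null set, a superlevel set of $U$.*
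3. *(Remez inequality.) If $\sup_KU=1$, then $|\{U<t\}|\le|\{U_\lambda<t\}|$ for all $t>0$. In particular, the integral defining Tian's $\alpha$-invariant has the exact supremum*
$$\sup\Big\{\int_{K/T}e^{-a\varphi}\ :\ \varphi\text{ is }\omega_\lambda\text{-psh},\ \sup\varphi=0\Big\}=\prod_{\gamma>0}\frac1{1-a\theta_\gamma},\qquad 0<a<\frac1m .$$

Part 1 is the curved form of (1). For $K=SU(n+1)$ and $\lambda=m\varpi_1$, the quantity $\|U\|_{(p)}$ is the $L^p$ norm on $\mathbb C^n$ for the probability measure proportional to $(1+|z|^2)^{-pm-n-1}dz$. Rescaling $z$ by $\sqrt{2m}$ and letting $m\to\infty$ gives (1) for log-psh functions of polynomial growth. Part 2 is the flag manifold counterpart of the Nicola–Tilli theorem [NT].

### 1.3. Method

Zhang [Zh], in a strategy related to that of Frank and Lieb [FL], sums second variations at a maximizer and evaluates the sum by Casimir identities. Section 5 uses a version of that computation. For powers, the Euler–Lagrange equation controls the resulting cross term, because $x^2\Phi''$ is proportional to $x\Phi'$. For general $\Phi$ it does not.

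We overcome this in two steps. First we apply the rank-one inequality on the fibres of a $\mathbb P^1$-bundle $G/B\to G/P$. This replaces the point mass $\Phi''=\delta_t$ by a weight proportional to $x^{-1/m}\mathbf 1_{x>t}$. We then control the cross term for exactly this weight, using the Kiselman–Loeb minimum principle and Berndtsson's complex Prékopa theorem. The curvature condition needed in the second step holds if the fibration belongs to a simple root on which $\lambda$ is largest.

## 2. The mass function

We use the following standard facts.

**Integration** ([He], Ch. I, §5). With a suitable Haar measure $dn$ on $N^-$, if $F\ge0$ is measurable and $F(xb)=e^{-\sigma_{2\rho}(b)}F(x)$ for $b\in B$, then
$$\int_KF(k)\,dk=\int_KF(gk)\,dk=\int_{N^-}F(n)\,dn\qquad(g\in G). \tag{4}$$
Since $U_\lambda=1$ on $N^-$, the integral in (2) equals $\int_{N^-}e^{-\sigma_{\lambda+2\rho}}dn$. Its value $1/d_\lambda$ is the Gindikin–Karpelevich formula for a complex group ([He], Ch. IV).

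**Averages.** Positive averages of log-psh functions are log-psh (compare [GKLZ], §2). Indeed, $U$ is log-psh exactly when $|e^F|U$ is psh for every local holomorphic function $F$.

**Compactness** ([Hö], §3.2). A sequence of psh functions $\phi_i$ on $G$ that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ and a.e. to a psh function $\phi$. Along that subsequence, $\limsup\phi_i\le\phi$ everywhere.

For $U\in\mathcal P_\lambda$ define the *mass function*
$$M(g)=d_\lambda\int_KU(gk)\,dk=d_\lambda\int_KU(k)\,e^{-\sigma_{\lambda+2\rho}(g^{-1}k)}\,dk. \tag{5}$$
The second formula follows from (4). It shows that $M$ is a positive real-analytic function on $G/K$. The translate $U^g=U(g\,\cdot)/M(g)$ is a normalized element of $\mathcal P_\lambda$.

Let $H_0\in\mathfrak a$ satisfy $\beta(H_0)=2$ for all simple $\beta$, and put $a_s=e^{sH_0/2}$.

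**Lemma 1.** *Let $U\in\mathcal P_\lambda$.*

*(a) The function $I(s)=e^{-s\lambda(H_0)}M(a_s)$ is convex and nonincreasing on $\mathbb R$, and tends to $U(e)$ as $s\to\infty$. Consequently $U\le M(e)$ on $K$.*

*(b) If $U(e)=M(e)$, or if $I'(0)=0$, then $U=U(e)U_\lambda$.*

*(c) The normalized elements of $\mathcal P_\lambda$ form a compact subset of $L^1(K)$.*

*(d) If $U(e)>0$, then $U^{a_s}\to U_\lambda$ in $L^1(K)$ as $s\to\infty$.*

*Proof.* (a) For $n\in N^-$, the element $\delta_\zeta n=e^{\tau H_0/2}ne^{-\tau H_0/2}$ is a polynomial function of $\zeta=e^{-\tau}$, with $\delta_0n=e$. The probability measure $d\pi=d_\lambda e^{-\sigma_{\lambda+2\rho}}dn$ is invariant under $\delta_\zeta$ for $|\zeta|=1$. By (4),
$$I(s)=\int_{N^-}U(\delta_{e^{-s}}n)\,d\pi(n).$$
So $I(s)$ is an average of circle means, at radius $e^{-s}$, of the subharmonic functions $\zeta\mapsto U(\delta_\zeta n)$. These means are convex in $s$ and decrease to $U(e)$. This proves the statements about $I$. Applying them to $U(k\,\cdot)$ gives $U(k)\le M(e)$.

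(b) Either hypothesis makes $I$ constant on $[0,\infty)$, hence on $\mathbb R$ by analyticity. So for a.e. $n$, all circle means about $0$ of $\zeta\mapsto U(\delta_\zeta n)$ equal $U(e)$. This function is then harmonic and nonnegative on $\mathbb C$, hence constant. Thus $U=U(e)U_\lambda$ a.e. on $N^-B$. Psh functions that agree a.e. agree everywhere.

(c) Normalized functions satisfy $U\le e^{\sigma_\lambda}$ by (a), and $\sup_KU\ge1/d_\lambda$. So any sequence of them has a subsequence converging a.e. on $G$ to a nonzero log-psh function, which inherits the transformation law. By that law the convergence holds a.e. on $K$. It is also bounded, so it holds in $L^1(K)$.

(d) We have $U^{a_s}(e)=U(e)/I(s)\to1$. Every limit point is therefore normalized and at least $1$ at $e$. By (a) and (b) it equals $U_\lambda$. ∎

Fix $t\in(0,1)$ from now on. For $x\ge0$ put
$$\Psi(x)=\int_0^1(x\xi^m-t)_+\,d\xi .$$
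Then $\Psi'(x)=\frac1{m+1}\big(1-(t/x)^{1+1/m}\big)_+$ is bounded and Lipschitz, and
$$\Psi(x)+mx\Psi'(x)=(x-t)_+,\qquad \psi(x):=x^2\Psi''(x)=\frac tm\Big(\frac tx\Big)^{1/m}\mathbf 1_{x>t}. \tag{6}$$
We set $\Psi''(t)=0$, so that $\psi$ is lower semicontinuous. For smooth $u$, the second-order chain rule for $\Psi(u)$ holds a.e. and in distributions.

## 3. Rank one

In this section $G=SL_2(\mathbb C)$ and $\lambda=m\varpi_1$. View $G/K$ as hyperbolic $3$-space of curvature $-1$. The distance from $K$ to $hK$ is $r(h)=\log\|h\|_{\rm op}^2$, and $r\mapsto ka_rK$ is a unit speed geodesic.

The next identity refines the $SU(2)$ inequality of [LS1] (see also [Fr, KNOT]). We prove it directly, since we need real $m$, nonsmooth $U$, and the remainder.

**Proposition 2.** *Let $U\in\mathcal P_\lambda$ and $u(r,k)=e^{-mr}M(ka_r)$. Then $|\nabla\log M|\le m$, and*
$$\Psi(M(e))-\int_K(U-t)_+\,dk=\frac12\int_0^\infty(1-e^{-2r})\,\mathcal D(r)\,dr, \tag{7}$$
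*where*
$$\mathcal D(r)=\int_K\psi(u(r,k))\,\big(m^2-|\nabla\log M|^2(ka_r)\big)\,dk\ \ge0 .$$

*Proof.* Lemma 1(a), applied to left translates of $U$, gives $M(gka_r)\le e^{mr}M(g)$ for $r\ge0$. This is the gradient bound. The same lemma shows that $u(r,k)$ decreases to $U(k)$ as $r\to\infty$.

The kernel in (5) is $e^{-(m+2)b}$, where $b$ is a Busemann function. Since $|\nabla b|=1$ and $\Delta b=2$, we get $\Delta M=m(m+2)M$. In polar coordinates this reads
$$u_{rr}+2(m+\coth r)u_r+2m(\coth r-1)u+\frac{\Delta_{S^2}u}{\sinh^2r}=0 .$$
We also have
$$u^2\big(m^2-|\nabla\log M|^2\big)=-2muu_r-u_r^2-\frac{|\nabla_{S^2}u|^2}{\sinh^2r}.$$

Put $\mathcal A(r)=\int_K\Psi(u)\,dk$ and $\mathcal B(r)=\int_Ku\Psi'(u)\,dk$. The functions $\mathcal A'$ and $\mathcal B$ are locally Lipschitz on $[0,\infty)$, and $\mathcal B'-\mathcal A'=\int_K\Psi''(u)uu_r\,dk$. Integrating by parts on $S^2$ gives, for a.e. $r$,
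$$\mathcal A''+2(m+\coth r)\mathcal A'+2m(\coth r-1)\mathcal B=\int_K\Psi''(u)\Big(u_r^2+\frac{|\nabla_{S^2}u|^2}{\sinh^2r}\Big)dk=-2m(\mathcal B'-\mathcal A')-\mathcal D .$$
Let $w=1-e^{-2r}$. Then $w(\coth r-1)=w'$ and $2w\coth r=2+w'$. Multiplying by $w$, we obtain
$$(w\mathcal A'+2\mathcal A+2mw\mathcal B)'=-w\mathcal D .$$
At $r=0$ the bracket equals $2\Psi(M(e))$. Since $\mathcal A$ is bounded, $\mathcal A'\to0$ along some sequence $r\to\infty$. Along that sequence the bracket tends to $2\int_K(\Psi(U)+mU\Psi'(U))\,dk$. By (6), this proves (7). ∎

## 4. The key inequality

Return to general $G$. **Choose a simple root $\alpha$ with $\lambda_\alpha=m=\max_\beta\lambda_\beta$.**

Let $G_\alpha\cong SL_2(\mathbb C)$ be the corresponding subgroup and $K_\alpha=G_\alpha\cap K\cong SU(2)$. Let $P=G_\alpha ZN_P$ be the parabolic subgroup generated by $G_\alpha$ and $B$. Here $Z=\exp((\ker\alpha)_{\mathbb C})$ commutes with $G_\alpha$, and $N_P$ is the unipotent radical. If $\eta_\alpha=0$, then $\sigma_\eta$ vanishes on $G_\alpha N_P$, and $\sigma_\eta(gp)=\sigma_\eta(g)+\sigma_\eta(p)$ for $p\in P$.

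For $U\in\mathcal P_\lambda$ define the fibre mass
$$Y(g)=(m+1)\int_{K_\alpha}U(gl)\,dl .$$
It is log-psh and right $K_\alpha$-invariant. With $\lambda'=\lambda-m\alpha/2$, it satisfies
$$Y(gzn)=e^{\sigma_{\lambda'}(z)}Y(g)\qquad(z\in Z,\ n\in N_P). \tag{8}$$

For fixed $g$, the function $h\mapsto U(gh)$ on $G_\alpha$ is either zero or belongs to the class of Section 3, with mass function $h\mapsto Y(gh)$. Where $Y(g)>0$, let $j(g)$ be the length of the hyperbolic gradient of $h\mapsto\log Y(gh)$ at $h=e$. By Proposition 2, $0\le j\le m$. Put
$$\nu(g)=\lambda'+\tfrac12 j(g)\,\alpha\ \in\mathfrak a^* .$$
Thus $\nu(g)=\lambda$ exactly when $j(g)=m$.

**Proposition 3.** *Let $U\in\mathcal P_\lambda$ be smooth and positive, and let $H\in\mathfrak a$ be dominant. Then*
$$\int_K\psi(Y(k))\left[\frac d{ds}\Big|_{s=0}\log Y(e^{sH/2}k)-\nu(k)(H)\right]dk\le0 . \tag{9}$$

The proof uses two tools.

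**Berndtsson's theorem** ([Be], Theorem 1.1). *Let $\phi_\tau$ be a family of metrics on the anticanonical bundle of a Fano manifold, whose local weights are jointly psh in the complex parameter $\tau$ and the point. Then $\tau\mapsto-\log\int e^{-\phi_\tau}$ is subharmonic.*

The manifold $G/P$ is Fano. Its anticanonical weight is $\chi=2\rho-\alpha$, the sum of the roots of $N_P$, and $\sigma_\chi$ is the invariant metric. So the theorem takes the following form, which is trivial if $G/P$ is a point.

**(B)** *Let $w$ be continuous and psh on $\{\operatorname{Re}\tau>0\}\times G$, with $w(\tau,gp)=w(\tau,g)+\sigma_\chi(p)$ for $p\in P$. Then $\tau\mapsto-\log\int_Ke^{-w(\tau,k)}dk$ is subharmonic.*

The second tool is a case of the minimum principle of Kiselman [Ki] and Loeb [Lo]. We include a proof.

**Lemma 4.** *Let $X$ be a complex manifold. Let $F$ be continuous and psh on $X\times SL_2(\mathbb C)$, with $F(x,hl)=F(x,h)$ for $l\in SU(2)$. If $W(x)=\inf_hF(x,h)$ is finite and continuous, then $W$ is psh.*

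*Proof.* Let $x(\zeta)$ be a holomorphic map into $X$, defined near the closed unit disc, and let $\varepsilon>0$. By continuity there is a step function $h(\zeta)$ on the unit circle with $F(x(\zeta),h(\zeta))\le W(x(\zeta))+\varepsilon$.

The Fejér means $Q_i$ of $hh^*$ are uniformly positive definite matrix trigonometric polynomials. They converge boundedly a.e. to $hh^*$. By the matrix Fejér–Riesz theorem [Ro], $Q_i=C_iC_i^*$ on the circle, where $C_i$ is a matrix polynomial invertible on the closed disc.

Then $h_i=C_i/\sqrt{\det C_i}$ is holomorphic near the closed disc with values in $SL_2(\mathbb C)$, and $h_ih_i^*\to hh^*$ boundedly a.e. on the circle. The value $F(x,h)$ is a continuous function of $x$ and $hh^*$. Writing $\oint$ for the mean over the circle, we get
$$W(x(0))\le F(x(0),h_i(0))\le\oint F(x,h_i)\ \longrightarrow\ \oint F(x,h)\le\oint W(x)+\varepsilon .$$
Letting $\varepsilon\to0$ gives the submean inequality. ∎

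*Proof of Proposition 3.*

**Step 1: a psh family of anticanonical metrics.** Put
$$\varpi'=\varpi_\alpha-\alpha/2,\qquad \eta=2\rho-\lambda/m-\varpi_\alpha .$$
Both vanish on $\alpha^\vee$. For simple $\beta\ne\alpha$ we have $\varpi'_\beta=-\alpha(\beta^\vee)/2\ge0$ and, by the choice of $\alpha$, $\eta_\beta=2-\lambda_\beta/m>0$. So $\sigma_{\varpi'}$ and $\sigma_\eta$ are psh. Moreover,
$$\lambda'/m+\varpi'+\eta=\chi. \tag{10}$$

Let $\kappa(g)=\max_{l\in K_\alpha}\log\|glv_\alpha\|^2$. This function is continuous, psh, left $K$-invariant and right $K_\alpha$-invariant. It satisfies $\kappa(gzn)=\kappa(g)+\sigma_{\varpi'}(z)$ for $z\in Z$ and $n\in N_P$. Since $v_\alpha$ generates the standard representation of $G_\alpha$, we have $\kappa(h)=r(h)$ for $h\in G_\alpha$.

For $s=\operatorname{Re}\tau\ge0$, $g\in G$ and $h\in G_\alpha$, define
$$F(\tau,g,h)=\frac1m\log Y(e^{\tau H/2}gh)+\max\Big\{\kappa(gh)-\frac{s\,\alpha(H)}2,\ \sigma_{\varpi'}(g)\Big\}+\sigma_\eta(g)-\frac{s\,\lambda'(H)}m ,$$
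and let $W(\tau,g)=\inf_hF(\tau,g,h)$.

The function $F$ is continuous, jointly psh, and invariant under $h\mapsto hl$ for $l\in K_\alpha$. For $p=h_0zn\in P$, equations (8) and (10) give $F(\tau,gp,h)=F(\tau,g,h_0h)+\sigma_\chi(p)$. Therefore
$$W(\tau,gp)=W(\tau,g)+\sigma_\chi(p). \tag{11}$$

For $g=k\in K$, the maximum in $F$ equals $(r(h)-s\alpha(H)/2)_+$. This is the hyperbolic distance from $hK_\alpha$ to the ball of radius $s\alpha(H)/2$ about the origin. The first term of $F$ is $1$-Lipschitz in $hK_\alpha$, by Proposition 2. So the infimum is attained in that ball:
$$mW(\tau,k)=\min_{r(h)\le s\alpha(H)/2}\log Y(e^{\tau H/2}kh)-s\lambda'(H). \tag{12}$$
By (11) and (12), $W$ is finite and continuous on $\{s\ge0\}\times G$. By Lemma 4 it is psh for $s>0$.

Taylor expansion in (12) gives, uniformly in $k$ as $s\downarrow0$,
$$mW(s,k)=\log Y(k)+sE(k)+O(s^2), \tag{13}$$
where
$$E(k)=\frac d{ds}\Big|_{0}\log Y(e^{sH/2}k)-\frac{j(k)\alpha(H)}2-\lambda'(H).$$
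This is exactly the bracket in (9).

**Step 2: $\sup_{s\ge0}W(s,k)<\infty$ for a.e. $k$.** Almost every $k$ lies in $N^-B$. Since $G_\alpha=(G_\alpha\cap B^-)K_\alpha$, we have $N^-B\subset B^-N_PK_\alpha$. So $kl=bn$ for some $l\in K_\alpha$, $b\in B^-$ and $n\in N_P$.

Write $H=H'+\frac12\alpha(H)\alpha^\vee$ with $H'\in\ker\alpha$. In (12) take $h=l\exp(-s\alpha(H)\alpha^\vee/4)$, for which $r(h)=s\alpha(H)/2$. By (8),
$$e^{mW(s,k)}\le Y(e^{sH/2}kh\,e^{-sH'/2})=Y(e^{sH/2}bn\,e^{-sH/2})=Y(e^{sH/2}b\,e^{-sH/2}).$$
Because $H$ is dominant and $b\in B^-$, the last argument stays in a compact subset of $G$ for $s\ge0$.

**Step 3: monotonicity.** We use the fact that a convex function bounded above on $[0,\infty)$ is nonincreasing, as in Berndtsson–Lempert [BL]. Apply (B) to $w=\max\{W-\frac1m\log t,\ \sigma_\chi\}$, and put
$$\mathcal V(\tau)=\int_K\exp\Big(-\big(W(\tau,k)-\tfrac1m\log t\big)_+\Big)dk .$$
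By (12), $W(s+i\vartheta,k)=W(s,e^{i\vartheta H/2}k)$, and $e^{i\vartheta H/2}\in K$. So $\mathcal V$ depends only on $s$. Thus $-\log\mathcal V$ is convex and continuous on $[0,\infty)$.

By Step 2, the integrand of $\mathcal V(s)$ is bounded below by an a.e. positive function independent of $s$. So $-\log\mathcal V$ is bounded above, and $\mathcal V$ is nondecreasing. By (13) and dominated convergence,
$$0\le m\,\mathcal V'(0+)=-\int_{\{Y>t\}}(t/Y)^{1/m}E\,dk-\int_{\{Y=t\}}E_+\,dk .$$
In view of (6), this implies (9). ∎

## 5. A subsolution on the symmetric space

Let $\mathfrak p=i\operatorname{Lie}K$, with the Killing inner product. Give $G/K$ the invariant metric for which $s\mapsto ge^{sX/2}K$ has speed $|X|$ for $X\in\mathfrak p$. In this section $\nabla$ and $\Delta$ refer to this metric.

For $U\in\mathcal P_\lambda$, define $\mu(g)\in\mathfrak p$ by
$$\langle\mu(g),X\rangle=\frac d{ds}\Big|_0\log M(ge^{sX/2}).$$
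Then $\mu(gk)=\operatorname{Ad}(k^{-1})\mu(g)$. Let $\mu^+(g)\in\mathfrak a$ be the dominant element of the $\operatorname{Ad}K$-orbit of $\mu(g)$. Put
$$y=\frac YM,\qquad f(g)=\int_K\Psi(y(gk))\,dk .$$

**Proposition 5.** *For every $U\in\mathcal P_\lambda$, the function $f$ is locally Lipschitz on $G/K$. In the sense of distributions,*
$$\Delta f+2\langle\nabla\log M,\nabla f\rangle\ \ge\ \int_K\psi(y(gk))\,\big|\nu(gk)-\mu^+(g)\big|^2dk. \tag{14}$$

*Proof.* **Step 1: smooth positive $U$.** For $X\in\mathfrak g=\operatorname{Lie}G$ let
$$\partial_XF(g)=\frac{\partial}{\partial z}\Big|_{z=0}F(ge^{zX}),$$
where $\partial/\partial z$ is the Wirtinger derivative. This is a complex-linear action of $\mathfrak g$ on smooth functions. For an orthonormal basis $(X_i)$ of $\mathfrak p$, put
$$\mathcal C=\sum_i\partial_{X_i}^2,\qquad\Gamma(F_1,F_2)=\sum_i\partial_{X_i}F_1\,\partial_{X_i}F_2 .$$
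The Casimir operator $\mathcal C$ commutes with right translations. The form $\Gamma$ is the complex *bilinear* Killing pairing of the covectors $\partial F_1,\partial F_2\in\mathfrak g^*$.

If $F$ is right $K$-invariant and $X\in\mathfrak p$, then $F(ge^{zX})$ depends only on $\operatorname{Re}z$. Hence on such functions $\mathcal C=\Delta$ and $\Gamma(F_1,F_2)=\langle\nabla F_1,\nabla F_2\rangle$.

The transformation law gives $\partial_HU=\lambda(H)U$ for $H\in\mathfrak a$, and $\partial_XU=0$ for $X\in\operatorname{Lie}N$. Thus $\mathcal CU=cU$ with $c=\langle\lambda,\lambda+2\rho\rangle$. Averaging on the right gives $\mathcal CY=cY$ and $\mathcal CM=cM$.

So the operator $\mathcal L=\mathcal C+2\Gamma(\log M,\cdot)$ annihilates $y=Y/M$. By the chain rule,
$$\mathcal L\,\Psi(y)=\psi(y)\Big(\Gamma(\log Y,\log Y)-2\Gamma(\log Y,\log M)+|\mu|^2\Big). \tag{15}$$

We compute the first term. Write $\mathfrak g=\mathfrak n_P^-\oplus\mathfrak l\oplus\mathfrak n_P$, where $\mathfrak l=(\ker\alpha)_{\mathbb C}\oplus\operatorname{Lie}G_\alpha$. The outer summands are isotropic, dual to each other, and orthogonal to $\mathfrak l$. By (8), the covector $\partial\log Y$ vanishes on $\mathfrak n_P$. So its Killing square equals that of its restriction to $\mathfrak l$.

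On $\ker\alpha$ this restriction is $\lambda'$, again by (8). On $\mathfrak p\cap\operatorname{Lie}G_\alpha$ it is real, because $Y$ is right $K_\alpha$-invariant. The curve $e^{s\alpha^\vee/2}K_\alpha$ has hyperbolic speed one, so this component is $K_\alpha$-conjugate to $j\alpha/2$. Therefore
$$\Gamma(\log Y,\log Y)=|\lambda'|^2+|j\alpha/2|^2=|\nu|^2 .$$

Now consider the cross term. Choose the representative $g$ of $gK$ so that $\mu(g)=\mu^+(g)=:H$. Then
$$\operatorname{Re}\Gamma(\log Y,\log M)(gk)=\operatorname{Re}\,\partial_{\operatorname{Ad}(k^{-1})H}\log Y(gk)=\frac d{ds}\Big|_0\log Y(ge^{sH/2}k).$$
The fibre mass of $U^g$ at $k\in K$ is $y(gk)$. Proposition 3, applied to $U^g$, therefore gives
$$\int_K\psi(y(gk))\operatorname{Re}\Gamma(\log Y,\log M)(gk)\,dk\le\int_K\psi(y(gk))\,\langle\nu(gk),\mu^+(g)\rangle\,dk .$$

The operator $\mathcal L$ commutes with right translation by $K$. Averaging the real part of (15) over $gK$ yields
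$$\mathcal Lf\ge\int_K\psi(y)\big(|\nu|^2-2\langle\nu,\mu^+\rangle+|\mu^+|^2\big)(gk)\,dk,$$
which is (14).

**Step 2: general $U$.** Let $U_\varepsilon(g)=\int_G\xi_\varepsilon(x)U(xg)\,dx$, where $\xi_\varepsilon\ge0$ is a smooth compactly supported approximate identity. Then $U_\varepsilon\in\mathcal P_\lambda$ is smooth. It is positive because $U>0$ a.e.

Left convolution commutes with right averages and right derivatives. So $M_\varepsilon\to M$ in $C^\infty_{\rm loc}$. The function $Y$ and its first right derivatives along $G_\alpha$ are locally bounded, by Proposition 2, so their convolutions converge to them in $L^1_{\rm loc}(G)$.

Along a sequence $\varepsilon\to0$ we thus have $y_\varepsilon\to y$ and $\nu_\varepsilon\to\nu$ a.e., $\mu_\varepsilon^+\to\mu^+$ locally uniformly, and $f_\varepsilon\to f$ in $L^1_{\rm loc}$. Test (14) for $U_\varepsilon$ against a nonnegative test function. The left side converges. Since $\psi$ is lower semicontinuous, Fatou's lemma on the right side gives (14) for $U$.

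**Step 3: regularity.** Write $g^{-1}k\in Kb$, where $b=b(g,k)\in AN$ depends smoothly on $(g,k)$. By (4),
$$f(g)=\int_K\Psi\Big(\frac{Y(kb^{-1})}{M(g)}\Big)e^{-\sigma_{2\rho}(b)}\,dk .$$
By (8) and the bound $j\le m$, the function $p\mapsto Y(kp)$ is locally Lipschitz on $P\supset AN$, uniformly in $k$. Hence $f$ is locally Lipschitz. ∎

## 6. Proofs of the main results

### Proof of Theorem B

The bound $U\le1$ on $K$ is Lemma 1(a).

**The inequality.** For normalized $U$ put $J(U)=\int_K\Psi(Y(k))\,dk$. Proposition 2, applied on each fibre, gives
$$\int_K(U-t)_+\,dk=\int_K\int_{K_\alpha}(U(kl)-t)_+\,dl\,dk\le J(U). \tag{16}$$

Equality holds in (16) for $U_\lambda$. Indeed, $K_\alpha$ fixes $v_\beta$ for $\beta\ne\alpha$, and $lv_\alpha$ is uniformly distributed on the unit sphere of a copy of $\mathbb C^2$. So $l\mapsto U_\lambda(kl)$ has the law of $Y(k)\xi^m$, with $\xi$ uniform on $[0,1]$. The inner integral is then $\Psi(Y(k))$.

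The functional $J$ is continuous in $L^1(K)$. By Lemma 1(c), it attains its maximum on the normalized functions. Let $U$ be any maximizer. Then $f(g)=J(U^g)$ attains its maximum over $G/K$ at the base point.

By Proposition 5, $f$ is a locally Lipschitz weak subsolution of $\operatorname{div}(M^2\nabla f)=0$. The strong maximum principle ([GT], Theorem 8.19) says that such a function is constant if it attains an interior maximum on a connected manifold. So $f$ is constant.

Choose $k_0\in K$ with $U(k_0)>0$. By Lemma 1(d),
$$\max J=J(U)=\lim_{s\to\infty}J(U^{k_0a_s})=J(U_\lambda)=\int_K(U_\lambda-t)_+\,dk .$$
Together with (16), this proves (3).

Since $f$ is constant, (14) also shows that every maximizer of $J$ satisfies
$$\nu(g)=\mu^+(g)\quad\text{for a.e. }g\in G\text{ with }y(g)>t. \tag{17}$$

**Equality.** Coherent functions give equality, by invariance of $dk$. Conversely, suppose that equality holds in (3). Then $U$ maximizes $J$, and the remainder (7) vanishes on almost every fibre.

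Since $t<1$, we have $J(U)=\int_K(U_\lambda-t)_+>0$. So $\{k\in K:Y(k)>t\}$ has positive measure. For a.e. $k$ in this set, the weight $\psi(u)$ in (7) is positive for small $r$, and the remainder is zero. This forces $j(kh)=m$ for all $h\in G_\alpha$ near $e$. By (8), we get $\nu(kb)=\lambda$ and $y(kb)>t$ for all $b\in AN$ near $e$.

By Fubini's theorem on $G=KAN$, the set $\{y>t,\ \nu=\lambda\}$ has positive measure in $G$. By (17), there is $g\in G$ with $\mu^+(g)=\lambda$. After multiplying $g$ on the right by an element of $K$, we have $\mu(g)=\lambda$. In particular
$$\frac d{ds}\Big|_0\log M(ga_s)=\lambda(H_0).$$
By Lemma 1(b), $U(g\,\cdot)$ is a multiple of $U_\lambda$. Write $g^{-1}=bk_0$ with $b\in B^-$ and $k_0\in K$. Left translation by $b$ multiplies $U_\lambda$ by a constant. Hence $U$ is a multiple of $U_\lambda(k_0\,\cdot)$.

**General $\Phi$.** There is an affine function $\ell$ such that
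$$\Phi(x)=\ell(x)+\int_{(0,1/2]}(t-x)_+\,\Phi''(dt)+\int_{(1/2,1)}(x-t)_+\,\Phi''(dt),$$
where $\Phi''$ is a nonnegative measure. Since $U$ and $U_\lambda$ have the same integral, (3) and its equality statement also hold with $(t-x)_+$ in place of $(x-t)_+$. Integrate in $t$, using Tonelli's theorem. If $\Phi$ is not affine then $\Phi''\ne0$, which gives the equality statement. ∎

### Proof of Theorem A

The centre of $K$ acts on $V$ by scalars. So we may replace $K$ by the simply connected cover of its derived group. The case $\dim V=1$ is trivial. Otherwise let $\lambda\ne0$ be the highest weight, and extend the representation holomorphically to $G$.

The function $U(g)=\langle gv,Dgv\rangle$ is a sum of squared moduli of holomorphic functions, so it belongs to $\mathcal P_\lambda$. It is normalized, by Schur orthogonality and Weyl's formula $\dim V=d_\lambda$. Realizing $v$ as $\bigotimes_\beta v_\beta^{\otimes\lambda_\beta}$ shows that $U_\lambda(g)=|\langle v,gv\rangle|^2$. Theorem B now gives the inequality.

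Finally, $U$ determines $D$. Indeed, $\langle g'v,Dgv\rangle$ is holomorphic in $g$ and antiholomorphic in $g'$, so it is determined by its diagonal, and the vectors $gv$ span $V$. Thus $U$ is coherent exactly when $D$ is a coherent state. ∎

### Proof of Corollary C

By (2), $\int_KU_\lambda^p=1/d_{p\lambda}=\prod_{\gamma>0}(1+p\theta_\gamma)^{-1}$ for $p>0$. Moments determine a law on $[0,1]$. So $U_\lambda$ has the law of $\prod_\gamma\xi_\gamma^{\theta_\gamma}$, where the $\xi_\gamma$ are independent and uniform on $[0,1]$. In particular this law has no atoms, and the moment formula holds for all $p>-1/m$.

1. Scale $U$ so that $\|U\|_{(q)}=1$. Then $U^q$ is normalized in $\mathcal P_{q\lambda}$. Apply Theorem B with $\Phi(x)=-x^{p/q}$ if $p>0$, and with $\Phi(x)=x^{p/q}$ if $p<0$. In both cases $\|U\|_{(p)}\ge1$, with equality exactly for coherent $U$.

2. Write $\Omega^*=\{U_\lambda>t\}$ with $0<t<1$. Then
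$$\int_\Omega U\le t|\Omega|+\int_K(U-t)_+\le t|\Omega^*|+\int_K(U_\lambda-t)_+=\int_{\Omega^*}U_\lambda .$$
The second inequality is an equality exactly when $U$ is coherent. In that case the first is an equality exactly when $\Omega=\{U>t\}$ up to a null set.

3. Put $c_q=\|U\|_{(q)}$. By Lemma 1(a), $c_q\ge\sup_KU=1$. Apply Theorem B to $(U/c_q)^q\in\mathcal P_{q\lambda}$, with $\Phi(x)=(1-(c_q/t)^qx)_+$. This gives
$$\int_K\big(1-(U/t)^q\big)_+\le\int_K\big(1-(c_qU_\lambda/t)^q\big)_+\le|\{U_\lambda<t\}| .$$
As $q\to\infty$, the left side tends to $|\{U<t\}|$. Integrating the resulting inequality over levels gives
$$\int_KU^{-a}\le\int_KU_\lambda^{-a}=\prod_{\gamma>0}(1-a\theta_\gamma)^{-1},$$
and $U=U_\lambda$ attains this bound. ∎
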